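\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[scale=0.8]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\Comp}{\mathbb C}
\newcommand{\eps}{\varepsilon}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\Mat}{\mathrm M}
\newcommand{\Kc}{\mathcal K}
\newcommand{\Bd}{\mathcal B}
\newcommand{\Zs}{\mathcal Z}
\newcommand{\KK}{\mathrm{KK}}

\begin{document}

\title{Tensorially prime tracially AF algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every infinite-dimensional simple separable unital nuclear tracially AF algebra shares its Elliott invariant and its KK-class with continuum many exact tracially AF algebras $A$ which are tensorially prime. These algebras fail to absorb the Jiang-Su algebra $\Zs$ wherever this is possible: for a unital subalgebra $B\subseteq A$, the relative commutant $A_\omega\cap B'$ contains $\Zs$ unitally if and only if the inclusion $B\to A$ is a nuclear map. Their finite tensor products have unique prime factorization up to stable isomorphism.
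\end{abstract}

\maketitle

\section{Introduction}

Following Lin (\cite{LinTAF}), a simple separable unital C*-algebra $A$ is called tracially AF (TAF) when, given a finite set $\mathcal F\subseteq A$, a number $\eps>0$, and a non-zero $a\in A^+$, one can find a non-zero finite-dimensional sub-C*-algebra $F$ whose unit $p$ has these properties:
\begin{enumerate}
\item $p$ commutes with the elements of $\mathcal F$ to within $\eps$,
\item the elements of $p\mathcal Fp$ are within $\eps$ of $F$, and
\item $\overline{aAa}$ contains a projection equivalent to $1-p$.
\end{enumerate}

By a theorem of Matui and Sato (\cite{MS}), an infinite-dimensional nuclear TAF algebra absorbs the Jiang-Su algebra $\Zs$ tensorially. Niu and Wang (\cite{NW}, with an appendix by Eckhardt) proved that nuclearity cannot be weakened to exactness here. Their examples come from a construction of D\u{a}d\u{a}rlat (\cite{Dad}), who had used it to find non-nuclear models of AF algebras. The same construction has since produced an exact TAF algebra which is neither $\Zs$-absorbing nor KK-equivalent to a nuclear algebra (Moradi and Amini, \cite{MA}), and exact TAF algebras with the UCT which are not stably isomorphic to their opposites (Moradi, \cite{Mor}). See also \cite{AGJP} for purely infinite algebras which are not $\Zs$-absorbing, and \cite{FL} for non-exact models of Elliott invariants.

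These results leave open whether a TAF algebra must split off \emph{some} infinite-dimensional tensor factor. A simple unital C*-algebra is \emph{tensorially prime} if it is not the tensor product of two infinite-dimensional C*-algebras. Familiar examples owe their primeness to a prime tracial von Neumann algebra, as $\mathrm C^*_{\mathrm{red}}(\mathbf F_2)$ does (see \cite{Oz}, \cite{Mac}), or to a failure of comparison (\cite{Ror}). Neither reason can apply to an infinite-dimensional TAF algebra, since it has comparison and its extremal traces generate the hyperfinite II$_1$ factor.

We show that there are nevertheless continuum many tensorially prime exact TAF algebras $A$ with any admissible Elliott invariant (Theorem \ref{main}). For these algebras we also determine exactly where $\Zs$-absorption fails. If $B$ is a unital sub-C*-algebra of any infinite-dimensional TAF algebra $A$ and the inclusion is nuclear, then the method of Matui and Sato places a unital copy of $\Zs$ in $A_\omega\cap B'$. In our examples the converse holds for every $B$: if the inclusion is not nuclear, then $A_\omega\cap B'$ has a finite-dimensional representation. The case $B=A$ recovers the existence theorem of Niu and Wang. Finally, a finite tensor product of these algebras has, up to stable isomorphism, only the obvious tensor factorizations.

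The last two statements are C*-algebraic counterparts of Ozawa's solidity theorem (\cite{Oz}) and of the prime factorization theorem of Ozawa and Popa (\cite{OP}). As in those papers, the main tool is the theorem of Akemann and Ostrand (\cite{AO}). Here it is applied to a family of non-tracial representations, like the one studied by Niu and Wang. The additional point is that this family detects nuclearity of maps into $A$, because Haagerup's multipliers (\cite{Haa}) carry the von Neumann algebra of $\mathbf F_2$ back into the reduced C*-algebra. The idea that maximal tensor products remember the seed of D\u{a}d\u{a}rlat's construction, which we use to tell our examples apart, appears in a different form in \cite{MA} and \cite{Mor}.

\section{The main theorem and its proof}

The symbols $\otimes$ and $\odot$ stand for the minimal and the algebraic tensor product. We write $A\sim B$ for stable isomorphism, $\mathcal M(A)$ for the multiplier algebra, and $A_\omega$ for the norm ultrapower along a fixed free ultrafilter on $\mathbb N$. A completely positive (c.p.) map is \emph{nuclear} if it is a point-norm limit of c.p.\ factorizations through matrix algebras. Nuclear maps are closed under sums, point-norm limits, and composition with c.p.\ maps. Our reference for these matters is \cite{BO}.

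Throughout, $G=\mathbf F_2$. The C*-algebras generated by its left and right regular representations are denoted by $Q$ and $R$, and $\mathrm L(G)=Q''$. Both $Q$ and $R$ are simple (\cite{Pow}), non-nuclear, and have the completely contractive approximation property, or CCAP (\cite{DH}).

We use the following facts about an infinite-dimensional TAF algebra $C$ (see \cite{LinTAF}, \cite{LinBook}). It is quasidiagonal and has real rank zero, and its non-zero corners are TAF. Projections satisfy $p\precsim q$ whenever $\tau(p)<\tau(q)$ for all $\tau\in\mathrm T(C)$, and traces determine the order on $\mathrm K_0(C)$. In the definition of TAF one can arrange that $1-p$ is uniformly small in trace. Moreover, each pure state $\varphi$ is excised by projections (\cite{AAP}): there are $f_1\geq f_2\geq\cdots$ with $\varphi(f_m)=1$ and
\begin{equation}\label{excise}
\lim_{m\to\infty}\norm{f_mcf_m-\varphi(c)f_m}=0,\quad c\in C.
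\end{equation}
Indeed, let $(1-f_m)$ be an approximate unit of projections for $\{c:\varphi(c^*c)=\varphi(cc^*)=0\}$. The sequence $(f_m)$ is not eventually constant, as $C$ has no minimal projection.

\subsection{A variant of D\u{a}d\u{a}rlat's construction}\label{construction}

Fix an infinite-dimensional nuclear TAF algebra $C$ and a non-empty compact metrizable space $X$. Put $\Omega=X\times(0,1]^2$, and let $\Omega^+=\Omega\cup\{\infty\}$ be its one-point compactification.

We obtain the seed algebra from a cone, as in the appendix of \cite{NW}. The cone $\mathrm C_0((0,1])\otimes Q$ is quasidiagonal (\cite{Voi}), so it has asymptotically multiplicative and asymptotically isometric c.p.\ contractions $\gamma_k$ into matrix algebras $\Mat_{d_k}$. Let $D\subseteq\prod_k\Mat_{d_k}$ consist of the sequences $(z_k)$ such that $\norm{z_k-\gamma_k(y)}\to0$ for some $y$ in the cone, and set
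$$J=\mathrm C_0((0,1]\times X)\otimes D.$$
Then $J$ is separable, non-unital, contractible, and residually finite-dimensional. With the nuclear ideal $J_0=\mathrm C_0((0,1]\times X)\otimes\bigoplus_k\Mat_{d_k}$, there is an exact sequence
\begin{equation}\label{seed}
0\to J_0\to J\to\mathrm C_0(\Omega)\otimes Q\to0
\end{equation}
with a c.p.\ contractive section. For $t\in\Omega^+$, let $\ev_t:\widetilde J\to Q$ be evaluation at $t$, defined on the unitization. It is surjective for $t\in\Omega$, and $\ev_\infty$ is scalar valued.

Fix a pure state $\varphi$ of $C$ and projections $f_m$ as in \eqref{excise}. Regard $C$ as acting on the GNS space $H$, with cyclic vector $\xi$, and let $e$ be the projection onto $\Comp\xi$.

\begin{lem}\label{rows}
Let $\mathcal G\subseteq C$ be finite and let $\eps>0$. There is $k$ such that, for all large $m$, there is a row $V=(v_1,\dots,v_k)$ over $C$ satisfying
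\begin{enumerate}
\item $v_1=f_m$ and $v_i^*v_j=\delta_{ij}f_m$,
\item $\dist(cV,V\Mat_k(\Comp))<\eps$ for $c\in\mathcal G$, and
\item $\tau(VV^*)<\eps$ for $\tau\in\mathrm T(C)$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $C$ is quasidiagonal and $C\cap\Kc(H)=0$, Voiculescu's theorem gives finite rank projections $P\geq e$, of arbitrarily large rank $k$, with $\norm{[P,c]}<\eps$ for $c\in\mathcal G$. Choose an orthonormal basis $\xi_1=\xi,\xi_2,\dots,\xi_k$ of $PH$, and by Kadison transitivity choose $y_j\in C$ with $y_j\xi=\xi_j$ and $y_1=1$. Put $Y_m=(y_1f_m,\dots,y_kf_m)$. By \eqref{excise}, $Y_m^*Y_m-1_k\otimes f_m\to0$. Multiply the last $k-1$ entries on the left by $1-f_m$, and take the polar decomposition of the row they form. For large $m$ this gives rows $V_m$ which satisfy (1), with $\norm{V_m-Y_m}\to0$.

For the scalar matrix $\alpha=[\langle c\xi_j,\xi_i\rangle]_{ij}$, \eqref{excise} gives $\norm{cY_m-Y_m\alpha}\to\norm{(1-P)cP}$. This proves (2). By (1), $\tau(f_m)\leq1/k$ for large $m$ and all $\tau$. Since the rank could have been taken arbitrarily large, $\sup_\tau\tau(f_m)\to0$, and (3) follows.
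\end{proof}

Fix dense sequences $(c_i)$ in $C$ and $(x_i)$ in $J$, and finite-dimensional representations $\rho_1,\rho_2,\dots$ of $J$ such that every tail of the sequence is separating. We choose inductively projections $e_n=f_{m_n}$, rows $V_n$ of length $k_n$, and homomorphisms
$$\sigma_n:J\to(e_n-e_{n+1})C(e_n-e_{n+1}).$$
Suppose that $\sigma_1,\dots,\sigma_{n-1}$ have been chosen. Apply Lemma \ref{rows}, with $\eps=1/n$, to the set consisting of
\begin{equation}\label{Gn}
c_i\quad\text{and}\quad\sum_{j<n}\sigma_j(x_i),\qquad i\leq n,
\end{equation}
and their adjoints. This gives $m_n$ and $V_n$. Next choose $m'>m_n$ with $f_{m'}\neq e_n$. Let $\sigma_n$ be $\rho_n$ followed by a (possibly non-unital) embedding of the matrix algebra into the corner of $C$ determined by $e_n-f_{m'}$. At the next step, require $m_{n+1}\geq m'$.

Let $U_n$ be the universal unital C*-algebra generated by a unital copy of $C$ and a homomorphism $s_n:J\to e_nU_ne_n$. Define $U_n\to U_{n+1}$ to be the identity on $C$ and to send
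$$s_n(x)\mapsto\sigma_n(x)+s_{n+1}(x),\quad x\in J.$$
Denote the inductive limit by $A=A(C,X)$; the choices made above are suppressed. We also write $s_n$ for the resulting map into $A$, and for its unital extension $\widetilde J\to e_nAe_n$. Note that $A$ is generated by $C$ and $s_1(J)$.

\begin{thm}\label{main}
Let $C$ be an infinite-dimensional simple separable unital nuclear TAF algebra, let $X$ be a non-empty compact metrizable space, and let $A=A(C,X)$.
\begin{enumerate}
\item $A$ is a simple separable unital TAF algebra. It is not nuclear, but it has the CCAP and so is exact. The inclusion $C\to A$ is a KK-equivalence and induces an isomorphism of Elliott invariants.
\item For every sub-C*-algebra $B\subseteq A$ containing $1_A$, the following are equivalent:
\begin{enumerate}
\item the inclusion $B\to A$ is nuclear;
\item for each $m$ there is a unital homomorphism $\Mat_m\oplus\Mat_{m+1}\to A_\omega\cap B'$;
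\item $\Zs$ embeds unitally into $A_\omega\cap B'$;
\item $A_\omega\cap B'$ has no non-zero finite-dimensional representation.
\end{enumerate}
\item $A$ is tensorially prime. More generally, let $A_i=A(C_i,X_i)$, $i=1,\dots,n$, and let $B_1,\dots,B_m$ be any C*-algebras with
$$A_1\otimes\cdots\otimes A_n\sim B_1\otimes\cdots\otimes B_m.$$
Then $\{1,\dots,n\}$ can be partitioned into sets $I_1,\dots,I_m$ such that $B_j\sim\bigotimes_{i\in I_j}A_i$ for each $j$. (The $I_j$ may be empty, and an empty tensor product is $\Comp$.)
\item If $A(C,X)\cong A(C',X')$, then $X\times(0,1]^2$ and $X'\times(0,1]^2$ are homeomorphic. For each $C$, the algebras $A(C,X)$ represent continuum many stable isomorphism classes.
\end{enumerate}
\end{thm}

\begin{rem}
By the range theorem of Elliott and Gong (\cite{EG}), the Elliott invariant of any infinite-dimensional TAF algebra is that of a nuclear one, so all these invariants occur in (1). The implications (a)$\Rightarrow$(b)$\Rightarrow$(c)$\Rightarrow$(d) hold in every infinite-dimensional TAF algebra (Proposition \ref{relMS}). Thus (2) says that $A$ has as little relative $\Zs$-absorption as a TAF algebra can have. Condition (a) cannot be replaced by nuclearity of $B$, since $C$ has non-nuclear subalgebras (\cite{Bla}). In (3), stable isomorphism cannot be replaced by isomorphism, since matrix algebras can be moved between the factors.
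\end{rem}

\subsection{Local structure of $A$}

There is a unital homomorphism $\pi:A\to\Bd(H)\otimes\widetilde J$ determined by
\begin{equation}\label{defpi}
\pi(c)=c\otimes1,\qquad\pi(s_n(x))=\Big(\sum_{j\geq n}\sigma_j(x)\Big)\otimes1+e\otimes x,\qquad c\in C,\ x\in J,
\end{equation}
where the sum converges strongly. Indeed, the summands have orthogonal supports under $e_n$, and the formulas are compatible with the connecting maps. Let $\Phi:A\to\widetilde J$ be $\pi$ followed by the slice map of the vector state of $\xi$. Then $\Phi\circ s_n=\id$.

Write $V_n=(v_1,\dots,v_{k_n})$ and $q_n=V_nV_n^*\in C$. Define a unital homomorphism and a u.c.p.\ map by
\begin{align*}
\iota_n&:\Mat_{k_n}(\widetilde J)\to q_nAq_n,&\iota_n([y_{il}])&=\sum_{i,l}v_is_n(y_{il})v_l^*,\\
\Theta_n&:A\to\Mat_{k_n}(\widetilde J),&\Theta_n(a)&=[\Phi(v_i^*av_l)]_{il}.
\end{align*}
Then $\Theta_n\circ\iota_n=\id$. Also, $\Theta_n$ is the compression of $\pi$ by the projection $P_n$ onto the span of the orthonormal vectors $v_i\xi$. Put
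$$C_n=(1-q_n)C(1-q_n),\qquad E_n=\iota_n(\Mat_{k_n}(\widetilde J))\oplus C_n\subseteq A.$$

\begin{lem}\label{local}
\leavevmode
\begin{enumerate}
\item $\dist(a,E_n)\to0$ for every $a\in A$.
\item For each non-zero $b\in E_n$, there is a projection $z\in C$ which commutes with $E_n$ and satisfies $0\neq zb\in C$.
\item There are u.c.p.\ maps $\Lambda_n:A\to C_n$, factoring through matrix algebras, such that $\iota_n\Theta_n(a)+\Lambda_n(a)\to a$ for every $a\in A$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) The elements with this property form a sub-C*-algebra, so it suffices to consider $c_i$ and $s_1(x_i)$. If $c$ is one of the elements \eqref{Gn}, then $cq_n$ is within $1/n$ of $\iota_n(\Mat_{k_n}(\Comp))$, and so is $c^*q_n$. In particular $\norm{q_nc(1-q_n)}<1/n$, and hence $\dist(c,E_n)<2/n$. It remains to note that
$$s_1(x_i)=\sum_{j<n}\sigma_j(x_i)+s_n(x_i),\qquad s_n(x_i)=\iota_n(\mathrm{diag}(x_i,0,\dots,0)).$$

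(2) If $(1-q_n)b\neq0$, take $z=1-q_n$. Otherwise, consider $z_j=\sum_iv_i(e_j-e_{j+1})v_i^*$ for $j\geq n$. The projection $e_j-e_{j+1}$ commutes with $s_n(J)$, and $(e_j-e_{j+1})s_n(x)=\sigma_j(x)$ for $x\in J$. So $z_j$ commutes with $E_n$, and $z_jE_n\subseteq C$. The maps $y\mapsto(e_j-e_{j+1})s_n(y)$, $j\geq n$, separate the points of $J$. They therefore separate the points of $\widetilde J$, in which $J$ is an essential ideal. Hence $z_jb\neq0$ for some $j$.

(3) For $b\in E_n$ one has $[b,q_n]=0$, $q_nb=\iota_n\Theta_n(b)$, and $(1-q_n)b\in C_n$. By (1), these relations hold asymptotically for each $a\in A$. Since $C_n$ is nuclear, its identity map is approximated by u.c.p.\ factorizations through matrix algebras. By Arveson's theorem, the first map of such a factorization extends to $(1-q_n)A(1-q_n)$. Let $\Lambda_n$ be compression by $1-q_n$ followed by the extended factorization. As $A$ is separable, sufficiently good choices give (3).
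\end{proof}

\begin{prop}\label{TAF}
$A$ is a simple TAF algebra. The inclusion $C\to A$ is a KK-equivalence and induces an isomorphism of Elliott invariants.
\end{prop}

\begin{proof}
A proper ideal of $A$ meets $C$ trivially, and so meets each $E_n$ trivially by Lemma \ref{local}(2). The quotient map is then isometric on each $E_n$, and hence on $A$ by Lemma \ref{local}(1). So $A$ is simple.

Let $a\in A^+$ have norm one. Choose a positive $b$ in some $E_n$ with $\norm{a-b}<1/2$. Then $(b-1/2)_+$ is non-zero and Cuntz subequivalent to $a$, and by Lemma \ref{local}(2) it majorizes a non-zero element of $C^+$. Since $C$ has real rank zero, some non-zero projection $r\in C$ is equivalent to a projection in $\overline{aAa}$. Put $\delta=\min_{\tau\in\mathrm T(C)}\tau(r)>0$.

Given a finite set $\mathcal F\subseteq A$, choose $n>2/\delta$ so large that $\mathcal F$ is almost contained in $E_n$. Apply the TAF property of $C_n$ to the $C_n$-components of the approximating elements. We get a finite-dimensional algebra $F\subseteq C_n$ whose unit $p$ almost commutes with $\mathcal F$, almost compresses $\mathcal F$ into $F$, and satisfies $\tau(1-q_n-p)<\delta/2$ for $\tau\in\mathrm T(C)$. Then $\tau(1-p)<\delta$ for all such $\tau$, so $1-p\precsim r$. Thus $A$ is TAF.

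Let $\psi$ be a state of $A$ which restricts to a trace on $C$. Then $\psi(q_n)\to0$, so $\psi(a)=\lim_n\psi(\Lambda_n(a))$. The maps $\Lambda_n$ take values in $C$ and are asymptotically multiplicative, by Lemma \ref{local}. Hence $\psi$ is a trace and is determined by $\psi|_C$. It follows that restriction $\mathrm T(A)\to\mathrm T(C)$ is an affine homeomorphism.

Composing $s_n$ with a contraction of $J$ gives a deformation retraction of $U_n$ onto $C$. So each map $C\to U_n$ is a homotopy equivalence. The formula for $\iota_n$ makes sense in $U_n$, and $C_n\subseteq U_n$. Thus $\iota_n\Theta_n+\Lambda_n$ lifts to a u.c.p.\ map $A\to U_n$. By \cite[Proposition 2.6 and Lemma 2.7]{MN}, the existence of such asymptotic sections gives, for each separable $B$, the Milnor sequence
$$0\to{\varprojlim}^1\KK_1(U_n,B)\to\KK(A,B)\to\varprojlim\KK(U_n,B)\to0.$$
Therefore restriction $\KK(A,B)\to\KK(C,B)$ is bijective for all separable $B$, and $C\to A$ is a KK-equivalence. The induced map on $\mathrm K_0$ is an order isomorphism, because traces determine the order in both algebras.
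\end{proof}

\subsection{Representations which detect nuclearity}

On $\mathcal H=H\otimes\ell^2(G)$, consider the algebras
$$\mathcal S=\Bd(H)\otimes1+\Kc(H)\otimes Q\ \subseteq\ N=\Bd(H)\mathbin{\bar\otimes}\mathrm L(G).$$
We identify $R$ with $1\otimes R$, so that $R'=N$, and an operator $P$ on $H$ with $P\otimes1$.

\begin{defn}\label{detdef}
A \emph{detecting family} for a simple separable unital C*-algebra $A$ is a family of unital homomorphisms $\pi_t:A\to\mathcal S$, with $\pi_t(A)''=N$, such that $\id_A$ is a point-norm limit of finite sums of maps
\begin{equation}\label{elem}
a\mapsto\psi(P\pi_t(a)P).
\end{equation}
Here $P$ is a finite rank projection on $H$, and $\psi:P\Bd(H)P\otimes Q\to A$ is c.p.
\end{defn}

Since $A$ is unital, the norms of these sums tend to $1$. So an algebra with a detecting family inherits the CCAP from $Q$, and in particular it is exact. It is not nuclear, since $N$ is not injective.

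For $A=A(C,X)$ and $t\in\Omega^+$, put $\pi_t=(\id\otimes\ev_t)\circ\pi$. For each $a\in A$, the map $t\mapsto\pi_t(a)$ is norm continuous on $\Omega^+$.

\begin{prop}\label{hasdet}
$(\pi_t)_{t\in\Omega}$ is a detecting family for $A(C,X)$.
\end{prop}

\begin{proof}
By \eqref{defpi}, $\pi_t(A)\subseteq\mathcal S$. The algebra $\pi_t(A)''$ contains $\pi_t(C)''=\Bd(H)\otimes1$ and the elements $e\pi_t(s_1(x))e=e\otimes\ev_t(x)$. So it equals $N$.

Let $\mathcal C$ be the point-norm closure of the finite sums of maps \eqref{elem}. Since $\pi_t$ is faithful, every c.p.\ map $A\to\Mat_k$ is a limit of finite sums of maps $a\mapsto[\langle\pi_t(a)\eta_j,\eta_i\rangle]_{ij}$. One may take the $\eta_j$ in $PH\otimes\ell^2(G)$, with $P$ of finite rank. Thus $\mathcal C$ contains all nuclear maps $A\to A$. By Lemma \ref{local}(3), it remains to show that $\iota_n\Theta_n\in\mathcal C$.

Let $\varsigma:\widetilde J/J_0\to\widetilde J$ be a u.c.p.\ section, obtained from \eqref{seed}. Let $u$ be taken from a quasicentral approximate unit of $J_0$. Let $g_0,\dots,g_l$ be a fine partition of unity on $\Omega^+$, with sample points $t_0=\infty$ and $t_1,\dots,t_l\in\Omega$, and with $g_i(\infty)=0$ for $i\geq1$. Then the identity of $\widetilde J$ is a point-norm limit of maps
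$$y\mapsto u^{1/2}yu^{1/2}+\sum_{i=0}^l(1-u)^{1/2}\varsigma(g_i\otimes\ev_{t_i}(y))(1-u)^{1/2}.$$
The first term factors through $J_0$, and the term $i=0$ factors through $\Comp$, so both are nuclear. Each other term is a c.p.\ map composed with $\ev_{t_i}$. Insert the matrix amplification of this approximation between $\Theta_n$ and $\iota_n$. Since $(\id\otimes\ev_t)\Theta_n(a)=P_n\pi_t(a)P_n$, we get $\iota_n\Theta_n\in\mathcal C$.
\end{proof}

The next two lemmas contain all that we need about the free group.

\begin{lem}\label{mult}
There are u.c.p.\ maps $m_r:\mathrm L(G^n)\to Q^{\otimes n}$, $r>0$, such that $m_r(x)\to x$ in norm as $r\to0$, for each $x\in Q^{\otimes n}$. Consequently, a c.p.\ map into $\Mat_k(Q^{\otimes n})$ is nuclear if it is nuclear as a map into $\Mat_k(\mathrm L(G^n))$.
\end{lem}

\begin{proof}
Haagerup (\cite{Haa}) proved that $g\mapsto\exp(-r|g|)$ is positive definite on $G$, and that $\norm x\leq(k+1)\norm x_2$ if $x$ is supported on the set $G_k$ of words of length $k$. For operator coefficients $a_g$ and the canonical unitaries $u_g$, one has $\norm{\sum u_g\otimes a_g}\leq\norm{\sum\norm{a_g}u_g}$. By induction on $n$,
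$$\norm x\leq(k_1+1)\cdots(k_n+1)\norm x_2$$
if $x$ is supported on $G_{k_1}\times\cdots\times G_{k_n}$. Let $m_r$ be the u.c.p.\ multiplier of $\mathrm L(G^n)$ with symbol $\exp(-r\sum_i|g_i|)$. Grouped according to $(k_1,\dots,k_n)$, the Fourier series of $m_r(x)$ converges absolutely in norm. So $m_r(x)\in Q^{\otimes n}$. The convergence as $r\to0$ is clear on the group algebra, and follows on $Q^{\otimes n}$ by density.
\end{proof}

Let $\mathcal A$ be the C*-algebra generated by $Q$, $R$, and $\Kc(\ell^2(G))$. By the theorem of Akemann and Ostrand, in the form of \cite[Lemma 15.1.4]{BO}, there is a u.c.p.\ map $Q\otimes R\to\mathcal A$ which sends $x\otimes y$ to $xy$ modulo compact operators. As $Q\otimes R$ is simple, we obtain a semisplit exact sequence
\begin{equation}\label{AOseq}
0\to\Kc(\ell^2(G))\to\mathcal A\to Q\otimes R\to0.
\end{equation}
Put $\mathcal T=\Bd(H)\otimes R+\Kc(H)\otimes\mathcal A\subseteq\Bd(H)\otimes\mathcal A$. Let $\kappa:\mathcal T\to\Bd(H)\otimes Q\otimes R$ be induced by the quotient map in \eqref{AOseq}. Then $\mathcal T$ contains $\mathcal S$ and $R$, and $\kappa(ar)=a\otimes r$ for $a\in\mathcal S$ and $r\in R$.

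\begin{lem}\label{kernel}
For every C*-algebra $W$, the kernel of $\kappa\otimes\id$ on $\mathcal T\otimes W$ is $\Kc(\mathcal H)\otimes W$.
\end{lem}

\begin{proof}
Write an element of the kernel as $y+z$, with $y\in\Bd(H)\otimes R\otimes W$ and $z\in\Kc(H)\otimes\mathcal A\otimes W$. The map $\kappa\otimes\id$ is isometric on $\Bd(H)\otimes R\otimes W$. So, as a finite rank projection $P$ increases to $1_H$,
$$\norm{(1-P)y}=\norm{(\kappa\otimes\id)((1-P)z)}\to0.$$
Hence $y+z\in\Kc(H)\otimes\mathcal A\otimes W$. Since \eqref{AOseq} is semisplit, it stays exact after tensoring with $\Kc(H)\otimes W$. Thus $y+z\in\Kc(\mathcal H)\otimes W$. The reverse inclusion is clear.
\end{proof}

Let $A_1,\dots,A_n$ have detecting families, and let $H_0$ be a non-zero separable Hilbert space. Put $W=\Kc(H_0)\otimes A_1\otimes\cdots\otimes A_n$. For a choice $\mathbf t=(t_1,\dots,t_n)$ of one index from each family, let $\pi_{\mathbf t}$ be the representation $\id\otimes\pi_{t_1}\otimes\cdots\otimes\pi_{t_n}$, extended to $\mathcal M(W)$. It takes values in
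$$N_n=\Bd(H_0\otimes H^{\otimes n})\mathbin{\bar\otimes}\mathrm L(G^n)=(R^{\otimes n})'.$$

\begin{lem}\label{criterion}
Let $E\subseteq\mathcal M(W)$ be a non-degenerate exact sub-C*-algebra. Suppose that, for every $\mathbf t$, the representation $x\otimes r\mapsto\pi_{\mathbf t}(x)r$ of $E\odot R^{\otimes n}$ is continuous for the minimal norm. If $b\in\mathcal M(W)$ and $b^*Eb\subseteq W$, then the map $\beta:E\to W$, $\beta(x)=b^*xb$, is nuclear.
\end{lem}

\begin{proof}
Adjoin a unit to $E$ if necessary, and represent it faithfully and unitally on a Hilbert space $K$. By Arveson's theorem, the representation of $E\otimes R^{\otimes n}$ extends to a u.c.p.\ map on $\Bd(K)\otimes R^{\otimes n}$. Since $R^{\otimes n}$ lies in its multiplicative domain, it restricts to a u.c.p.\ map $\Bd(K)\to N_n$ which extends $\pi_{\mathbf t}|_E$. The inclusion $E\to\Bd(K)$ is nuclear by exactness. So $\pi_{\mathbf t}|_E$, and hence $\pi_{\mathbf t}\circ\beta$, is nuclear as a map into $N_n$.

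Compress $\pi_{\mathbf t}\circ\beta$ by a tensor product of finite rank projections on $H_0$ and on the copies of $H$. The result takes values in some $\Mat_k(Q^{\otimes n})$, and by Lemma \ref{mult} it is nuclear as a map into that algebra. Tensoring the approximations in Definition \ref{detdef}, we see that $\beta$ is a point-norm limit of finite sums of such compressions followed by c.p.\ maps into $W$. So $\beta$ is nuclear.
\end{proof}

\subsection{Relative commutants in $A_\omega$}

The following argument is modelled on Ozawa's proof of solidity (\cite{Oz}).

\begin{prop}\label{solid}
Let $A$ have a detecting family, and let $1_A\in B\subseteq A$ be a sub-C*-algebra. If $A_\omega\cap B'$ has no non-zero finite-dimensional representation, then the inclusion $B\to A$ is nuclear.
\end{prop}

\begin{proof}
Fix $t$, and let $T\subseteq\mathcal T$ be the C*-algebra generated by $\pi_t(B)$ and $R$. Suppose that $T$ contains a non-zero compact operator. Then it contains a non-zero finite rank projection $f$. If $(x_n)$ represents an element of $A_\omega\cap B'$, then $\lim_\omega\norm{[\pi_t(x_n),y]}=0$ for all $y\in T$. Hence
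$$(x_n)\mapsto\lim_{n\to\omega}f\pi_t(x_n)f$$
is a unital representation of $A_\omega\cap B'$ on $f\mathcal H$, contrary to the hypothesis.

By Lemma \ref{kernel}, $\kappa$ is therefore injective on $T$, and identifies $T$ with $B\otimes R$. This holds for every $t$, and $B$ is exact. So Lemma \ref{criterion} applies with $n=1$, $H_0=\Comp$, $E=B$, and $b=1$.
\end{proof}

For the converse we adapt the proof of property (SI) in \cite{MS}.

\begin{prop}\label{relMS}
Let $A$ be any infinite-dimensional TAF algebra, and let $1_A\in B\subseteq A$ be a sub-C*-algebra whose inclusion is nuclear. Then for each $m$ there is a unital homomorphism $\Mat_m\oplus\Mat_{m+1}\to A_\omega\cap B'$. The existence of these homomorphisms implies that $\Zs$ embeds unitally into $A_\omega\cap B'$.
\end{prop}

\begin{proof}
Let $F$ be a finite-dimensional algebra as in the definition of TAF, with $1-1_F$ small in trace. Choose a minimal projection $g$ in each summand of $F$. Projections in $A$ are weakly divisible (\cite[Section 5]{PR}), so $gAg$ contains a copy of $\Mat_m$ whose unit has arbitrarily small complement in trace. Spreading these copies by the matrix units of $F$ gives a copy of $\Mat_m$ which commutes with $F$ and lies under $1_F$. Passing to a sequence of such choices, we obtain a homomorphism $\gamma:\Mat_m\to A_\omega\cap A'$ such that $p=1-\gamma(1)$ is represented by projections whose traces tend to zero uniformly. Let $\epsilon_{ij}$ be the standard matrix units, and put $q=\gamma(\epsilon_{11})$.

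Let $f\in A$ be a non-zero projection. Every limit trace on $A_\omega$ takes a value at least $m^{-1}\min_\tau\tau(f)>0$ on the projection $fq$. By comparison in $A$, applied to representing sequences, for every $k$ there are $w_1,\dots,w_k\in A_\omega$ with
\begin{equation}\label{ws}
w_l^*w_{l'}=\delta_{ll'}p,\qquad fqw_l=w_l.
\end{equation}

Let $\mathcal F\subseteq B$ be a finite set containing $1$, and let $0<\eps<1$. By nuclearity and Arveson's theorem, there are u.c.p.\ maps $\alpha:A\to\Mat_k$ and $\psi:\Mat_k\to A$ with $\norm{\psi\alpha(a)-a}<\eps$ for $a\in\mathcal F$. The matrix $[\psi(\epsilon_{ij})]$ is positive, so we can write $\psi(\epsilon_{ij})=\sum_{l=1}^kb_{li}^*b_{lj}$ with $b_{lj}\in A$.

Let $\varphi$ be a pure state of $A$. Its GNS representation contains no non-zero compact operator. By Glimm's lemma (\cite[Section 1.7]{BO}), $\alpha$ is a point-norm limit of maps $a\mapsto[\varphi(y_i^*ay_j)]_{ij}$ with $y_j\in A$. Using \eqref{excise}, we can thus choose $y_1,\dots,y_k\in A$ and a non-zero projection $f\in A$ such that the elements
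$$fy_i^*ay_jf-\alpha(a)_{ij}f,\quad a\in\mathcal F,$$
are as small as we wish. Take $w_l$ as in \eqref{ws}, and put $s=\sum_{l,j}y_jw_lb_{lj}$. Since $p$ and $q$ commute with $A$, we have $qs=s$, and $s^*as$ is within $\eps$ of
$$\sum_{l,i,j}b_{li}^*\,\alpha(a)_{ij}\,p\,b_{lj}=\psi\alpha(a)p,\quad a\in\mathcal F.$$
So $\norm{s^*as-ap}<2\eps$ for $a\in\mathcal F$, and in particular $\norm s<2$.

A diagonal sequence argument now gives $s\in A_\omega$ with $qs=s$ and $s^*as=ap$ for all $a\in B$. Expanding $(as-sa)^*(as-sa)$ shows that it is zero. Thus $s\in A_\omega\cap B'$, $s^*s=p$, and $ss^*\leq q$. In $A_\omega\cap B'$, the $m+1$ projections $p$ and $\gamma(\epsilon_{i1})ss^*\gamma(\epsilon_{1i})$ are mutually equivalent, and so are the $m$ projections $\gamma(\epsilon_{i1})(q-ss^*)\gamma(\epsilon_{1i})$. Together they are orthogonal and sum to $1$. This gives the required homomorphism.

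Finally, $\Zs$ is the closure of an increasing union of prime dimension drop algebras (\cite{JS}). Each of these has two irreducible representations of coprime dimensions, so it maps unitally into $\Mat_m\oplus\Mat_{m+1}$ for large $m$. Another diagonal sequence argument gives a unital homomorphism $\Zs\to A_\omega\cap B'$, which is injective because $\Zs$ is simple.
\end{proof}

\subsection{Unique prime factorization}

In this subsection, $A_1,\dots,A_n$ are any algebras with detecting families. Write $[n]=\{1,\dots,n\}$ and $A_I=\bigotimes_{i\in I}A_i$ for $I\subseteq[n]$. Each $A_I$ is simple and exact, and it is nuclear only if $I=\emptyset$.

\begin{lem}\label{drop}
Suppose that $B\otimes E\sim A_{[n]}$ and that $E$ is not nuclear. Then there are a proper subset $I\subsetneq[n]$ and a C*-algebra $Y$ such that $B\otimes Y\sim A_I$.
\end{lem}

\begin{proof}
Stabilizing $B$, we may assume that $B\otimes E=W$, where $W=\Kc\otimes A_{[n]}$. Then $B$ and $E$ are simple, commuting, non-degenerate subalgebras of $\mathcal M(W)$. Choose $b\in B^+$ of norm one. The map $\beta:E\to W$, $\beta(x)=b^2\otimes x$, has a c.p.\ contractive left inverse, namely a slice map. So $E$ is exact, and $\beta$ is not nuclear. By Lemma \ref{criterion}, there is $\mathbf t$ for which the product representation of $E\odot R^{\otimes n}$ is not continuous for the minimal norm.

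Identify $A_i$ with $\pi_{t_i}(A_i)$. Let $T_i\subseteq\mathcal T$ be the C*-algebra generated by $A_i$ and $R$. It acts irreducibly on $\mathcal H$, and $\kappa$ maps it onto $A_i\otimes R$. For $S\subseteq[n]$, put
$$W_S=\Kc\otimes\bigotimes_{i\in S}T_i\otimes\bigotimes_{i\notin S}A_i,\qquad R_S=\bigotimes_{i\in S}R\subseteq\mathcal M(W_S).$$
The subalgebras $B$, $E$, and $R_S$ of $\mathcal M(W_S)$ commute and are non-degenerate, and $W_S$ is the closed span of $BER_S$. Let $\mu_S:E\otimes_{\max}R_S\to\mathcal M(W_S)$ be the product map, and put
$$Y_S=\mu_S\big(\ker(E\otimes_{\max}R_S\to E\otimes R_S)\big).$$
Then $Y_\emptyset=0$, while $Y_{[n]}\neq0$ by the choice of $\mathbf t$. Take a minimal set $S$ with $Y_S\neq0$, and write $Y=Y_S$. The closed span $L$ of $YB$ is a non-zero ideal of $W_S$.

Fix $i\in S$. Applying $\kappa$ in the $i$th factor gives a surjection
$$\kappa_i:W_S\to W_{S\setminus\{i\}}\otimes R,$$
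which we extend to multipliers. On algebraic tensors, $\kappa_i\circ\mu_S=\mu_{S\setminus\{i\}}\otimes\id_R$. By the minimality of $S$, this map is continuous for the minimal norm. Hence $\kappa_i(Y)=0$, and so $\kappa_i(L)=0$. In particular $\kappa$ is not injective on $T_i$. By Lemma \ref{kernel} and irreducibility, $T_i$ contains $\Kc(\mathcal H)$. By Lemma \ref{kernel} again, $\ker\kappa_i$ is the ideal of $W_S$ obtained by replacing $T_i$ with $\Kc(\mathcal H)$.

Put $I=[n]\setminus S$. The intersection of the ideals $\ker\kappa_i$ is the closed span of their product, so
$$L\subseteq\bigcap_{i\in S}\ker\kappa_i=\Kc\otimes\Kc(\mathcal H)^{\otimes S}\otimes A_I.$$
The algebra on the right is simple. Therefore it equals $L$, and $L\sim A_I$.

It remains to see that $L\cong B\otimes Y$. An irreducible representation of $L$ is faithful, and it extends to $\mathcal M(W_S)$. The extension is faithful on $B$ by simplicity. It is faithful on $Y$ because, for $y\in Y$, the equation $yL=0$ gives $yy^*B=0$ and hence $y=0$. The images of $B$ and $Y$ commute and together act irreducibly, so $B$ generates a factor. By the lemma of Murray and von Neumann on a factor and its commutant, the product map $B\odot Y\to L$ is injective. Thus $L$ is a C*-completion of $B\odot Y$, and maps onto $B\otimes Y$. As $L$ is simple, this map is an isomorphism.
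\end{proof}

\begin{prop}\label{UPF}
If $B_1\otimes\cdots\otimes B_m\sim A_{[n]}$, then there is a partition $[n]=I_1\sqcup\cdots\sqcup I_m$, with empty parts allowed, such that $B_j\sim A_{I_j}$ for each $j$.
\end{prop}

\begin{proof}
\emph{Step 1. If $B\otimes E\sim A_{[n]}$, then $B\sim A_I$ for some $I\subseteq[n]$. If $E$ is not nuclear, $I$ can be taken to be proper.}

We use induction on $n$. The case $n=0$ holds because tensor factors of elementary C*-algebras are elementary. Let $n\geq1$. If $E$ is not nuclear, combine Lemma \ref{drop} with the induction hypothesis. If $E$ is nuclear, then $B$ is not, and the case just treated gives $E\sim A_{I'}$ for some $I'$. Nuclearity forces $I'=\emptyset$, so $B\sim A_{[n]}$.

\emph{Step 2. If $A'_1,\dots,A'_l$ also have detecting families and $A'_{[l]}\sim A_{[n]}$, then the two lists agree up to order and stable isomorphism.}

We use induction on $l+n$, and regard the lists as multisets of stable isomorphism classes. If one list is empty then so is the other, by non-nuclearity. Otherwise, for each $k\in[l]$, Step 1 gives $A'_{[l]\setminus\{k\}}\sim A_I$ with $I\subsetneq[n]$. By the induction hypothesis, deleting any one term from the primed list leaves a proper sublist of the unprimed list. The same holds with the lists interchanged. In particular $l=n$.

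The case $n=1$ is now trivial. Let $n\geq2$, and suppose that some class $\mathfrak a$ occurs more often in the primed list than in the unprimed list. Then every primed term belongs to $\mathfrak a$, since deleting a term of another class would give a contradiction. Some unprimed term does not belong to $\mathfrak a$. Deleting a different unprimed term leaves a list which is not a sublist of the primed one. This contradiction proves Step 2.

To finish, Step 1 gives subsets $I_j\subseteq[n]$ with $B_j\sim A_{I_j}$. Then $A_{I_1}\otimes\cdots\otimes A_{I_m}\sim A_{[n]}$. By Step 2, the concatenation of the lists $(A_i)_{i\in I_j}$ agrees with $(A_i)_{i\in[n]}$ up to order and stable isomorphism. So the sets $I_j$ can be replaced by ones which partition $[n]$.
\end{proof}

\subsection{The algebra $A$ determines $\Omega$}

Return to $A=A(C,X)$. For $t\in\Omega^+$, let $\mathcal N(t)$ be the set of sub-C*-algebras $B\subseteq A$, unital or not, such that $\pi_t|_B:B\to N$ is nuclear.

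\begin{lem}\label{opens}
The set $\mathcal N(\infty)$ contains every sub-C*-algebra of $A$. The open subsets of $\Omega$ are exactly the sets $\{t\in\Omega:B\notin\mathcal N(t)\}$, where $B$ ranges over the sub-C*-algebras of $A$. In particular, for $t,t'\in\Omega$, the inclusion $\mathcal N(t)\subseteq\mathcal N(t')$ forces $t=t'$.
\end{lem}

\begin{proof}
Since $A$ is exact, $B\in\mathcal N(t)$ whenever $\pi_t(B)\subseteq\Bd(H)\otimes1$. This proves the first assertion. The sets in the second assertion are open because $t\mapsto\pi_t$ is point-norm continuous.

Conversely, let $O\subseteq\Omega$ be open. Let $J_O\subseteq J$ be the preimage of $\mathrm C_0(O)\otimes Q$ in \eqref{seed}, and put $B=s_1(J_O)$. If $t\notin O$, then $\pi_t(B)\subseteq\Bd(H)\otimes1$, so $B\in\mathcal N(t)$. If $t\in O$, then $\ev_t:J_O\to Q$ has a c.p.\ section, and $e\pi_t(s_1(x))e=e\otimes\ev_t(x)$. So the inclusion $Q\to\mathrm L(G)$ factors through $\pi_t|_B$ by c.p.\ maps. This inclusion is not nuclear, by Lemma \ref{mult} and the non-nuclearity of $Q$. Hence $B\notin\mathcal N(t)$. For the last assertion, take $O=\Omega\setminus\{t\}$.
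\end{proof}

\begin{prop}\label{space}
If $A(C,X)\cong A(C',X')$, then the corresponding spaces $\Omega$ and $\Omega'$ are homeomorphic.
\end{prop}

\begin{proof}
Identify the two algebras with $A$, and the two GNS spaces with $H$. Use primes for the data of the second construction. The maps $\pi_t\otimes\id$ define a homomorphism
\begin{equation}\label{field}
A\otimes_{\max}R\to\mathrm C(\Omega^+,N\otimes_{\max}R).
\end{equation}
By Proposition \ref{hasdet} and Lemma \ref{mult}, $\id_A$ is a bounded point-norm limit of finite sums of maps $\psi\circ\pi_t$, with $\psi:N\to A$ completely positive. Since c.p.\ maps are continuous on maximal tensor products, \eqref{field} is injective.

Let $s\in\Omega'$. The representation $a\otimes r\mapsto\pi'_s(a)r$ of $A\otimes_{\max}R$ is irreducible. Extend one of its vector states to a pure state of $\mathrm C(\Omega^+,N\otimes_{\max}R)$. The extension factors through evaluation at some $t\in\Omega^+$. So the representation factors through the image of $\pi_t\otimes\id$ in $N\otimes_{\max}R$. Extend it to a u.c.p.\ map $N\otimes_{\max}R\to\Bd(\mathcal H)$. The algebra $R$ lies in the multiplicative domain, so restriction to $N$ gives a u.c.p.\ map
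$$\Psi:N\to R'=N\quad\text{with}\quad\Psi\circ\pi_t=\pi'_s.$$
Therefore $\mathcal N(t)\subseteq\mathcal N'(s)$. By Lemma \ref{opens}, $t\neq\infty$.

By symmetry, there is $s'\in\Omega'$ with $\mathcal N'(s')\subseteq\mathcal N(t)\subseteq\mathcal N'(s)$. Lemma \ref{opens} gives $s'=s$, and so $\mathcal N(t)=\mathcal N'(s)$. Interchanging the two constructions, we see that this equality defines a bijection between $\Omega$ and $\Omega'$. It is a homeomorphism by the description of the open sets in Lemma \ref{opens}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Part (1) follows from Propositions \ref{TAF} and \ref{hasdet} and the observations after Definition \ref{detdef}.

In part (2), the implications (a)$\Rightarrow$(b)$\Rightarrow$(c) are Proposition \ref{relMS}. The implication (c)$\Rightarrow$(d) holds because $\Zs$ is simple and infinite-dimensional, and (d)$\Rightarrow$(a) is Proposition \ref{solid}.

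The factorization statement in part (3) is Proposition \ref{UPF}. With $n=1$ and $m=2$, it shows that if $A\cong B_1\otimes B_2$, then one of the factors is unital and stably isomorphic to $\Comp$. That factor is a matrix algebra, so $A$ is tensorially prime.

The first assertion of part (4) is Proposition \ref{space}. For an infinite set $\Sigma$ of positive integers, let $X_\Sigma$ be the one-point compactification of $\bigsqcup_{d\in\Sigma}[0,1]^d$. The connected components of $X_\Sigma\times(0,1]^2$ have dimensions $2$ and $d+2$, $d\in\Sigma$. Hence the algebras $A(C,X_\Sigma)$ are pairwise non-isomorphic. A unital algebra stably isomorphic to $A$ is a corner of $A\otimes\Kc$, and by separability there are only countably many such corners up to isomorphism. So the $A(C,X_\Sigma)$ represent continuum many stable isomorphism classes.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AAP} C. A. Akemann, J. Anderson, and G. K. Pedersen, \emph{Excising states of C*-algebras}, Canad. J. Math. 38 (1986), 1239--1260.

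\bibitem{AO} C. A. Akemann and P. A. Ostrand, \emph{On a tensor product C*-algebra associated with the free group on two generators}, J. Math. Soc. Japan 27 (1975), 589--599.

\bibitem{AGJP} M. Amini, N. Golestani, S. Jamali, and N. C. Phillips, \emph{Simple tracially $\Zs$-absorbing C*-algebras}, arXiv:2109.05192.

\bibitem{Bla} B. Blackadar, \emph{Nonnuclear subalgebras of C*-algebras}, J. Operator Theory 14 (1985), 347--350.

\bibitem{BO} N. P. Brown and N. Ozawa, \emph{C*-algebras and finite-dimensional approximations}, Grad. Stud. Math. 88, Amer. Math. Soc., 2008.

\bibitem{Dad} M. D\u{a}d\u{a}rlat, \emph{Nonnuclear subalgebras of AF algebras}, Amer. J. Math. 122 (2000), 581--597.

\bibitem{DH} J. De Canni\`ere and U. Haagerup, \emph{Multipliers of the Fourier algebras of some simple Lie groups and their discrete subgroups}, Amer. J. Math. 107 (1985), 455--500.

\bibitem{EG} G. A. Elliott and G. Gong, \emph{On the classification of C*-algebras of real rank zero, II}, Ann. of Math. 144 (1996), 497--610.

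\bibitem{FL} X. Fu and H. Lin, \emph{Non-amenable simple C*-algebras with tracial approximation}, arXiv:2101.07900.

\bibitem{Haa} U. Haagerup, \emph{An example of a non nuclear C*-algebra, which has the metric approximation property}, Invent. Math. 50 (1979), 279--293.

\bibitem{JS} X. Jiang and H. Su, \emph{On a simple unital projectionless C*-algebra}, Amer. J. Math. 121 (1999), 359--413.

\bibitem{LinTAF} H. Lin, \emph{Tracially AF C*-algebras}, Trans. Amer. Math. Soc. 353 (2001), 693--722.

\bibitem{LinBook} H. Lin, \emph{An introduction to the classification of amenable C*-algebras}, World Scientific, 2001.

\bibitem{Mac} C. MacMahon, \emph{1-bounded entropy for C*-algebras}, arXiv:2608.15409.

\bibitem{MS} H. Matui and Y. Sato, \emph{Strict comparison and $\Zs$-absorption of nuclear C*-algebras}, Acta Math. 209 (2012), 179--196.

\bibitem{MN} R. Meyer and R. Nest, \emph{The Baum-Connes conjecture via localisation of categories}, Topology 45 (2006), 209--259.

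\bibitem{Mor} M. Moradi, \emph{A simple purely-infinite C*-algebra not anti-isomorphic to itself}, arXiv:2612.33621.

\bibitem{MA} M. Moradi and M. Amini, \emph{On locally finite-dimensional traces II}, arXiv:2606.13924.

\bibitem{NW} Z. Niu and Q. Wang, \emph{A tracially AF algebra which is not $\Zs$-absorbing}, with an appendix by C. Eckhardt, arXiv:1902.03325.

\bibitem{Oz} N. Ozawa, \emph{Solid von Neumann algebras}, Acta Math. 192 (2004), 111--117.

\bibitem{OP} N. Ozawa and S. Popa, \emph{Some prime factorization results for type II$_1$ factors}, Invent. Math. 156 (2004), 223--234.

\bibitem{PR} F. Perera and M. R{\o}rdam, \emph{AF-embeddings into C*-algebras of real rank zero}, J. Funct. Anal. 217 (2004), 142--170.

\bibitem{Pow} R. T. Powers, \emph{Simplicity of the C*-algebra associated with the free group on two generators}, Duke Math. J. 42 (1975), 151--156.

\bibitem{Ror} M. R{\o}rdam, \emph{A simple C*-algebra with a finite and an infinite projection}, Acta Math. 191 (2003), 109--142.

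\bibitem{Voi} D. Voiculescu, \emph{A note on quasi-diagonal C*-algebras and homotopy}, Duke Math. J. 62 (1991), 267--271.

\end{thebibliography}

\end{document}
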